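\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalph}{Theorem}
\newtheorem{coralph}[theoremalph]{Corollary}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Hierarchical hyperbolicity of two-dimensional Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all two-dimensional Artin groups are hierarchically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $S$ and labels $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for distinct $s,t\in S$. The \emph{Artin group} $A_S$ is generated by $S$, and for each finite $m_{st}$ it has the relation $sts\cdots=tst\cdots$ with $m_{st}$ letters on each side. The pairs with finite labels are the edges of the \emph{defining graph}. The group $A_S$ is \emph{two-dimensional} if
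$$\frac{1}{m_{st}}+\frac{1}{m_{tr}}+\frac{1}{m_{sr}}\leq 1$$
whenever $s,t,r\in S$ are distinct. It is of \emph{large type} if no label equals $2$, and of \emph{hyperbolic type} if its Coxeter group is hyperbolic.

Hierarchically hyperbolic groups were introduced by Behrstock, Hagen and Sisto \cite{BHS1,BHS2}, and include right-angled Artin groups and braid groups. Hagen, Martin and Sisto, following Calvez and Wiest, asked which Artin groups are hierarchically hyperbolic. They proved that the ones of large and hyperbolic type are \cite[Thm~A]{HMS}. Their argument rests on a $\mathrm{CAT}(-1)$ metric on the \emph{modified Deligne complex} $\Phi$, and so it does not apply once $\Phi$ contains a Euclidean plane. Here we answer the question in dimension two, allowing both such planes and labels equal to~$2$.

\begin{theoremalph}
\label{thm:main}
Every two-dimensional Artin group is a hierarchically hyperbolic group.
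\end{theoremalph}

In particular this holds for all Artin groups of large type, and for the Euclidean Artin group of type $\widetilde G_2$. By \cite[Thm~A]{BHS3} and \cite[Thm~A and Cor~F]{HHP} we obtain the following.

\begin{coralph}
\label{cor:main}
Every two-dimensional Artin group has finite asymptotic dimension (hence is exact) and is semihyperbolic.
\end{coralph}

Exactness was proved for two-dimensional Artin groups of hyperbolic type by Horbez and Huang \cite{HH}. Artin groups of almost large type are systolic, hence semihyperbolic \cite{HO1}, and Blufstein, Chepoi, Gui and Osajda recently showed that they are exact \cite{BCGO1}; see also \cite{BCGO2} on the dimension of certain systolic complexes. As far as we are aware, none of the three properties in Corollary~\ref{cor:main} appears in the literature for all two-dimensional $A_S$.

The hyperbolic space at the top of the hierarchy is explicit. Besides its standard trees, $\Phi$ contains certain products of a tree and a line, which we call \emph{exotic regions} (see Section~\ref{sec:exotic}). Let $\widehat\Phi$ be the graph obtained from the $1$-skeleton of $\Phi$ by coning off all the standard trees and all the exotic regions.

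\begin{theoremalph}
\label{thm:largest}
Let $A_S$ be a two-dimensional Artin group with $|S|\geq 3$ and connected defining graph. Then $\widehat\Phi$ is hyperbolic and $A_S$ acts on it acylindrically. This action is the largest one: if $A_S$ acts acylindrically on a hyperbolic space $Z$, then there is a coarsely equivariant, coarsely Lipschitz map $\widehat\Phi\to Z$.
\end{theoremalph}

In hyperbolic type there are no exotic regions. In that case the first assertion is due to Martin and Przytycki \cite[Thm~A]{MP1}, who asked about the second.

The key idea comes from the classification of abelian subgroups by Martin and Przytycki \cite{MP2}. They observed that a Euclidean plane in $\Phi$ carries a \emph{polarisation}, and deduced that a periodic plane that is not tiled by squares has a distinguished direction. We prove a local form of this fact, which requires no periodicity (Lemma~\ref{lem:saddle}), and apply it to the flat parts of disc diagrams. This replaces negative curvature, both in the proof that $\widehat\Phi$ is hyperbolic and in the construction of the analogues of subsurface projections. Related descriptions of flats appear in \cite{HO2}, and minimal sets of the form tree times line were studied by Vaskou \cite[\S3]{Vas}.

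To conclude, we use the criterion of \cite{BHMS}. As in \cite{HMS,HRSS,Man}, we blow up the vertices of a graph to quasilines coming from quasimorphisms. Unlike in these articles, our graph can have $4$-cycles, which leads to a lattice-theoretic difficulty discussed in \cite{HMaS}. We avoid it by passing to a complex of chains, a device suggested by Kalmbach's construction of orthomodular lattices \cite{Kal}.

\smallskip

\noindent\textbf{Organisation of the article.} Section~\ref{sec:complex} collects facts about $\Phi$ and its links. In Section~\ref{sec:pola} we study polarisations of flat regions, and in Section~\ref{sec:exotic} we construct the exotic regions. In Section~\ref{sec:hyp} we show that $\widehat\Phi$ is hyperbolic. We describe the commutation graph in Section~\ref{sec:graph} and the projections in Section~\ref{sec:proj}. Theorems~\ref{thm:main} and~\ref{thm:largest} are proved in Section~\ref{sec:hier}.

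\section{Modified Deligne complex}
\label{sec:complex}

Let $G=A_S$ be two-dimensional. Until the proof of Theorem~\ref{thm:main} we assume that $|S|\geq 3$ and that the defining graph is connected. The words \emph{bounded} and \emph{short} refer to bounds that depend only on $G$.

The vertices of $\Phi$ are the cosets $\{g\}$, $g\langle s\rangle$ and $gA_{st}$, where $A_{st}=\langle s,t\rangle$ and $m_{st}<\infty$. They have \emph{types} $\emptyset,\{s\},\{s,t\}$, and we call them \emph{centres}, \emph{cyclic vertices}, and \emph{dihedral vertices} with \emph{label} $m_{st}$. The simplices are the chains of cosets. We identify $G$ with the set of centres. The union of the simplices containing a given centre is a \emph{chamber}. Each triangle is Euclidean, with angle $\frac\pi2$ at the cyclic vertex, and angle $\frac{\pi}{2m_{st}}$ at the dihedral vertex, opposite to a side of length $1$. By \cite{CD}, $\Phi$ is $\mathrm{CAT}(0)$ and $G$ is torsion-free. We fix $\varepsilon>0$ such that all the angles of the triangles lie in $\varepsilon\Z$.

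\begin{rem}
\label{rem:links}
The links of $\Phi$ have girth $\geq2\pi$. Thus an immersed path of length $\leq\pi$ in a link is a geodesic, and is determined by its endpoints and its initial direction. Consequently, suppose that a $\mathrm{CAT}(0)$ polygonal complex with links of diameter $\leq \pi$ is mapped to $\Phi$ isometrically on cells and by immersions on links. Then the map is a local isometry, and hence an isometric embedding \cite[Prop~II.4.14]{BH}.
\end{rem}

Let $M\subset\Phi$ be the union of the edges joining cyclic and dihedral vertices. A \emph{standard tree} is a translate $T=gT_s$ of the fixed-point set $T_s$ of some $s\in S$. We put $z_T=gsg^{-1}$. By \cite[Lem~4.3--Rm~4.6]{MP1}, $T$ is a convex subtree of $M$, all of whose edges have stabiliser $\langle z_T\rangle$, and it is the fixed-point set of $z_T^k$ for each $k\neq0$. Each edge of $M$ and each cyclic vertex lies in exactly one standard tree, and a vertex with label $2$ lies in exactly two. The stabiliser $G_T$ of $T$ centralises $z_T$, is finitely generated, and acts cocompactly on $T$. A segment or a line contained in a standard tree is called \emph{standard}.

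We view the link $L_p$ of $p=A_{st}$ as the graph with vertices $g\langle s\rangle,g\langle t\rangle$ and edges $g\in A_{st}$ of length $\frac\pi m$, where $m=m_{st}$. Consecutive edges of an immersed path have the form $g,gs^k$ or $g,gt^k$, and we call $k\neq 0$ the \emph{exponent} of this turn.

\begin{lem}[{\cite[Lem~3.1 and Rm~3.2]{MP2}}]
\label{lem:girth}
If $m\geq3$, then the exponents of a cycle of length $2\pi$ in $L_p$ are, up to a cyclic permutation,
$$k,\underbrace{1,\ldots,1}_{m-1},-k,\underbrace{-1,\ldots,-1}_{m-1},\qquad\text{where }k\neq0.$$
If $m=2$, then they are $k,l,-k,-l$.
\end{lem}

An immersed edge-path of length $\pi$ in $L_p$ is \emph{monotone} if $m=2$, or all its exponents equal $1$, or all its exponents equal $-1$.

\begin{lem}
\label{lem:monotone}
An immersed edge-path of length $\pi$ in $L_p$ is monotone if and only if its endpoints are tangent to the same standard tree. This holds whenever they are joined by three distinct such paths.
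\end{lem}

\begin{proof}
We can assume $m\geq 3$. The endpoints of a monotone path have the same stabiliser by the relation of $A_{st}$. Conversely, if the endpoints of $\gamma$ are tangent to $T$, apply Lemma~\ref{lem:girth} to $\gamma\cup z_T^2\gamma$. Among three paths with common endpoints, two form a cycle whose exponent at an endpoint is not $\pm1$, and Lemma~\ref{lem:girth} applies again.
\end{proof}

For $p$ with label $\geq3$, let $G_p$ be its stabiliser and let $z_p$ be the positive generator of the centre of $G_p$. Let $F_p$ be the simplicial graph obtained from $L_p$ by identifying the vertices tangent to the same standard tree.

\begin{lem}
\label{lem:dihedral}
Let $p$ have label $\geq3$ and let $T\neq T'$ be standard trees containing $p$.
\begin{enumerate}[(i)]
\item $F_p$ is hyperbolic. We have $G_p\cap G_T=\langle z_p,z_T\rangle\cong\Z^2$, and $z_T,z_{T'}$ do not commute. For $k\neq 0$, the only point fixed by $z_p^k$ is $p$.
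\item There is a real function $\chi_p$ on the vertices of $F_p$ other than $T$, canonical up to an additive constant, which varies by at most $1$ along edges and satisfies $\chi_p\circ z_T=\chi_p+1$.
\item There is a Lipschitz function $\rho\colon L_p\to\R$, unbounded on $\langle z_p\rangle$-orbits, such that the functions $\rho\circ g-\rho$, for $g\in G_p$, have bounded oscillation.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A_{st}$ act on $\partial\mathbb H^2=\R\cup\{\infty\}$ by $s(x)=x+2\cos\frac\pi m$ and $t=\iota s\iota$, where $\iota(x)=-1/x$. It is classical that the kernel is $\langle z_p\rangle$, that the image has index $\leq2$ in the Hecke group $\langle s,\iota\rangle$, and that the translates of the geodesic $(0,\infty)$ cut $\mathbb H^2$ into ideal $m$-gons. Mapping $T$ to the fixed point of the parabolic $z_T$ identifies $F_p$ with the $1$-skeleton of this tree of $m$-gons. This gives (i). For (ii), take a M\"obius coordinate in which $z_T$ is $x\mapsto x+1$, and note that no edge crosses the vertical edges.

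For (iii), lift $s,t$ to homeomorphisms with fixed points $x_s,x_t$ of the universal cover $\R$ of $\partial \mathbb H^2$. The two sides of the relation of $A_{st}$ differ by a deck transformation. It is trivial, since conjugation by a lift of $\iota$ interchanges them. Thus $A_{st}$ acts on $\R$, commuting with the deck group. Both lifts move points in the same direction and they have no common fixed point, so $z_p$ is a nontrivial deck transformation. Put $\rho(g\langle s\rangle)=gx_s$ and $\rho(g\langle t\rangle)=gx_t$, and extend linearly.
\end{proof}

\section{Polarisation}
\label{sec:pola}

The link of a centre is the defining graph with edge lengths $\pi-\frac{\pi}{m_{st}}$. Its cycles of length $2\pi$ are the $3$-cycles with labels $\{3,3,3\}$, $\{2,4,4\}$ or $\{2,3,6\}$, and the $4$-cycles with all labels $2$. The part of a chamber corresponding to such a cycle is a \emph{tile}. It is a Euclidean triangle or square with boundary in $M$.

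The reflections in the sides of a tile generate a \emph{triangular} or \emph{square tessellation} of $\R^2$. Its lines are \emph{mirrors}, and the closed strip between consecutive parallel mirrors is a \emph{band}. A vertex is \emph{special} if it lies on mirrors of all directions. By inspection, special vertices occur periodically along every mirror. Non-parallel mirrors meet at angle $\geq\frac\pi6$.

\begin{lem}
\label{lem:tiled}
Let $R$ be a closed convex region of $\R^2$ isometrically embedded in $\Phi$. Let $\Omega\subset R$ be a convex set whose distance from $\partial R-M$ exceeds the diameter of a chamber. Then the tiles contained in $R$ and meeting $\Omega$ cover $\Omega$, and form a part of a tessellation.
\end{lem}

\begin{proof}
Any point of $\Omega$ lies in a triangle of $\Phi$ whose interior meets $R$. This interior is disjoint from $\partial R$, so the triangle lies in $R$. Its centre is interior to $R$, and thus determines a tile, which lies in $R$ for the same reason. Two tiles of $R$ sharing an edge share an entire side, and have the same angles at its endpoints. Hence they are mirror images of each other.
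\end{proof}

\begin{defin}
A \emph{patch} over a convex subset $\Omega$ of a tessellation is a map to $\Phi$ from the union of the tiles meeting $\Omega$, sending tiles isometrically onto tiles, and tiles with a common side into distinct chambers. Such tiles have centres $g,gs^k$, and $k$ is the \emph{exponent} of their common side, crossed from the first tile to the second.
\end{defin}

By Lemma~\ref{lem:girth}, the sides that meet $\Omega$ and lie on one mirror have the same exponent when crossed in the same direction. Thus we can speak of the exponent of a mirror in a transverse direction. The mirror is \emph{long} if its exponent is not $\pm1$. Its \emph{natural co-orientation} points in the direction of positive exponent.

A co-orientation of the mirrors is \emph{polarised} at a vertex $p$ if some sector at $p$, called the \emph{positive sector}, lies on the positive side of all the mirrors through $p$. In the language of \cite{MP2}, this sector and the opposite one correspond to the endpoints of the chosen diagonal in the $2$-cell dual to $p$. By Lemma~\ref{lem:girth}, the natural co-orientation is polarised at all the vertices in $\Omega$. Since the sign of $k$ in that lemma is arbitrary, this stays true after reversing any set of long mirrors.

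A band is an \emph{inward} (respectively, \emph{outward}) \emph{switch} if both its mirrors are co-oriented into it (respectively, out of it). Note that among parallel switches the two kinds alternate.

\begin{lem}
\label{lem:saddle}
In a triangular tessellation, let $P$ be the parallelogram in which two non-parallel switches meet. If the co-orientation is polarised at all the vertices lying in $P$, then the switches are of the same kind.
\end{lem}

\begin{proof}
Call a corner of a tile \emph{polar} if its two sides are both co-oriented into the tile, or both out of it. Each triangle has a polar corner. At each vertex, the polar corners are exactly the positive sector and its opposite.

Suppose that $P$ contains $i$ interior and $b$ boundary vertices of the tessellation, and hence $2i+b-2$ tiles. In $P$ there are two polar corners at each interior vertex, and one at each vertex interior to a side. If the switches are of different kinds, then there are none at the four remaining vertices. Thus $2i+b-4\geq 2i+b-2$, which is absurd.
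\end{proof}

To treat long mirrors together with switches, go through each parallel class of mirrors meeting $\Omega$ in order, and co-orient every long mirror that has a predecessor oppositely to that predecessor. Keep the natural co-orientation on all other mirrors. This is the \emph{adapted} co-orientation. It is polarised, and each long mirror, except possibly the first of its class, bounds a switch.

A segment of a mirror in a triangular patch is \emph{coherent} with direction $\xi$ if $\xi$ is parallel to it and all the mirrors crossing it have exponent $1$ in the direction $\xi$.

\begin{prop}
\label{prop:coherent}
Let $\sigma$ be a segment in the boundary of a band $B$ of a triangular tessellation, and let $\Omega\subset B$ be the rectangle with side $\sigma$ spanning $B$. If a patch over $\Omega$ maps $\sigma$ to a standard segment, then $\sigma$ is a union of boundedly many segments, each of which is short or coherent.
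\end{prop}

\begin{proof}
Take the adapted co-orientation and, if necessary, reverse the mirror of $\sigma$ so that $B$ becomes a switch. By Lemma~\ref{lem:monotone}, the result is still polarised at the vertices interior to $\sigma$. By Lemma~\ref{lem:saddle}, all the switches crossing $B$ away from the ends of $\Omega$ are of the same kind. Hence there is at most one in each parallel class. Remove from $\sigma$ short segments around these switches and around its endpoints. On each remaining piece, the crossing mirrors have exponents $\pm1$ depending only on their parallel class. If the piece is not short, then it contains a special vertex, and so it is coherent by Lemma~\ref{lem:monotone}.
\end{proof}

\section{Exotic regions}
\label{sec:exotic}

\begin{defin}
Let $B$ be a band of a triangular tessellation and let $\xi$ be a unit vector along $B$. An \emph{exotic strip} with direction $\xi$ is the image of an isometric embedding $B\to\Phi$ sending tiles to tiles, such that each side shared by two tiles of $B$ has exponent $1$ in the direction $\xi$.
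\end{defin}

A triangular tile of $\Phi$, together with a unit vector $\xi$ parallel to a mirror of its tessellation, determines exactly one exotic strip. Indeed, the condition on the exponents dictates the centres of all the tiles. This is consistent, since around an interior vertex of $B$ we read a defining relation of $G$. The resulting map is an isometric embedding by Remark~\ref{rem:links}. In particular, there are finitely many orbits of exotic strips, and each coherent segment lies in the boundary of one.

By Lemma~\ref{lem:monotone}, the two boundary lines of an exotic strip $B$ lie in standard trees $T,T'$. Let $Y$ be the Bass--Serre tree of $\langle z_T\rangle*\langle z_{T'}\rangle$, with edge length the width of $B$. The translates of $B$ define a map $Y\times\R\to\Phi$, which is an isometric embedding by Remark~\ref{rem:links}. Its image $E$ is an \emph{exotic region}. We identify $E$ with $Y\times \R$, and call the lines $\{y\}\times\R$ \emph{vertical}. Any two points of $E$ lie in a plane $\lambda\times\R$, where $\lambda\subset Y$ is a line. All the non-vertical mirrors of such a plane have exponent $1$ in the direction $\xi$. Note also that $E$ contains every triangle of $\Phi$ that has an edge on a vertical mirror.

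\begin{lem}
\label{lem:recognise}
Consider a triangular patch over $\Omega$, and a vector $\xi$ parallel to a mirror. Suppose that all the mirrors meeting $\Omega$ and not parallel to $\xi$ have exponent $1$ in the direction $\xi$. Then the patch lies in an exotic region with direction $\xi$.
\end{lem}

\begin{proof}
Consider two tiles whose common side meets $\Omega$ and lies in a standard tree $T$. If the side is not parallel to $\xi$, then they determine the same exotic strip. Otherwise, their strips differ by a power of $z_T$.
\end{proof}

\begin{lem}
\label{lem:branch}
Let $\Pi\subset\Phi$ be a triangular plane. Suppose that a flat rectangle $R\subset\Phi$ meets $\Pi$ exactly in a side $\beta$ of $R$ of length $>2$. Then $\beta$ is standard. If moreover $\Pi$ lies in an exotic region $E$ with $R\cap E=\beta$, then $\beta$ is not vertical.
\end{lem}

\begin{proof}
The segment $\beta$ runs along edges that lie in at least three triangles. This excludes the edges joining centres to dihedral vertices. In a triangular tile, the edges from the centre to the cyclic vertices meet at angles $<\pi$, so a segment running along such edges has length $\leq2$. Thus $\beta\subset M$. At each dihedral vertex interior to $\beta$, its two directions are joined by three paths of length $\pi$, so $\beta$ is standard by Lemma~\ref{lem:monotone}. If $\beta$ were vertical, then $E$ would contain all the triangles along $\beta$.
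\end{proof}

\begin{lem}
\label{lem:zE}
To each exotic region $E$ one can equivariantly assign $z_E\in G$ acting trivially on $Y$ and translating $E$ in the direction $\xi$. For $k\neq0$ we have $\Min(z_E^k)=E$. The stabiliser $G_E$ of $E$ centralises $z_E$ and contains $(\langle z_T\rangle*\langle z_{T'}\rangle)\times\langle z_E\rangle$ with finite index.
\end{lem}

\begin{proof}
Two tiles of $B$ that differ by a type-preserving translation differ by an element of $G$. By the uniqueness of exotic strips, this element translates $B$. Let $z_E$ be the shortest such translation in the direction $\xi$. It preserves $T$ and $T'$, so it commutes with $z_T,z_{T'}$ and acts trivially on $Y$. Hence it does not depend on the choice of $B$ in $E$.

Every line of $\Phi$ parallel to a vertical line lies in $E$. Otherwise, together with its projection to $E$, it would bound a flat strip contradicting Lemma~\ref{lem:branch}. Thus $\Min(z_E^k)=E$. The group $G_E$ preserves the product structure of $E$ and, since it preserves exponents, also $\xi$. As it acts freely on the centres, it commutes with $z_E$. The last assertion follows since the subgroup in question acts cocompactly on $E$.
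\end{proof}

A path in $Y$ has at each interior vertex an exponent, that of the corresponding vertical mirror. A line $\lambda\subset Y$ is \emph{uniform} if for one of its orientations all these exponents equal $1$. Each edge of $Y$ lies in two uniform lines, and distinct uniform lines share at most one edge.

\begin{rem}
\label{rem:uniform}
Let $m$ be the largest label in $E$. In a plane $\lambda\times\R$, the positive sector at a special vertex has angle $\frac\pi m$ and is bounded by $\xi$. The direction of any coherent segment through that vertex also bounds this sector. Hence a non-vertical coherent segment that is not short lies over a uniform line, and its direction makes angle $\frac\pi m$ with $\xi$. Conversely, if $\lambda$ is uniform, then the positive sectors at all the special vertices are parallel, bounded by $\xi$ and a vector $\xi_\lambda$, and all the mirrors parallel to $\xi_\lambda$ are coherent.
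\end{rem}

\section{Hyperbolicity}
\label{sec:hyp}

We regard points of $\Phi$ as points of $\widehat\Phi$ by moving them to nearby vertices.

\begin{prop}
\label{prop:disc}
Round Euclidean discs isometrically embedded in $\Phi$ have bounded diameter in $\widehat\Phi$.
\end{prop}

\begin{proof}
We are free to decrease the radius by a bounded amount. Thus by Lemma~\ref{lem:tiled} we have a patch over a disc $\Omega_0$. Take concentric discs $\Omega_0\supset\Omega_1\supset\Omega_2$ whose radii differ by a large constant. Given two perpendicular directions, any point of $\Omega_2$ is joined to its middle by two segments in $\Omega_2$ with these directions. For a square tessellation we take the directions of the mirrors, and we are done since all the mirrors are standard. For a triangular tessellation we fix directions not parallel to any mirror, and consider one such oriented segment $\sigma$. We use the adapted co-orientation.

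\smallskip
\noindent\textbf{Step 1.} \emph{Order along $\sigma$ the switches whose midlines cross $\sigma$. Their direction changes boundedly many times.}
\smallskip

The midline of such a switch $B$ cuts off an arc of $\partial\Omega_1$ on its forward side. Let $2\theta(B)\in(0,2\pi)$ be the angle of this arc. Suppose that $B'$ comes after $B$. If they are parallel, then $\theta(B')<\theta(B)$. If they are non-parallel and of different kinds, then by Lemma~\ref{lem:saddle} their midlines do not meet in $\Omega_1$. Then the two arcs are nested and their midpoints are at angle $\geq\frac\pi6$, so $\theta(B')\leq\theta(B)-\frac\pi6$.

Let $B_1,\ldots,B_n$ be a subsequence alternating between two directions. Among the switches parallel to $B_{i+1}$, from $B_{i+1}$ to $B_{i+3}$, both kinds occur. Hence $\theta(B_{i+3})\leq\theta(B_i)-\frac\pi6$, and so $n\leq18$. Since there are at most six directions, this proves Step~1.

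\smallskip
By Step~1, after removing boundedly many short segments from $\sigma$, we are left with boundedly many pieces $\sigma'$ of the following form. The neighbourhood $\Omega'$ of $\sigma'$, of a large fixed radius, meets only switches of a single direction $d$. We can assume that $\sigma'$ is not short.

\smallskip
\noindent\textbf{Step 2.} \emph{Each $\sigma'$ lies in an exotic region.}
\smallskip

In each parallel class other than $d$, the mirrors meeting $\Omega'$ are not long and have the same co-orientation. Let $K$ be the open convex cone of vectors that are positive for all these classes. Suppose first that a switch meets $\sigma'$. Both its mirrors have special vertices in $\Omega'$, so $K$ meets both sides of $d$. Thus $K$ contains a vector $\xi$ parallel to $d$. If no switch meets $\sigma'$, then the mirrors of direction $d$ crossing $\sigma'$ also are not long and have the same co-orientation. In that case let $\xi$ bound the positive sector at a special vertex in $\Omega'$ of one of these mirrors. In both cases Lemma~\ref{lem:recognise} applies to $\sigma'$ and $\xi$.
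\end{proof}

An embedded piecewise geodesic loop in $\Phi$ is an edge-loop in a subdivision of $\Phi$. Hence it bounds a reduced disc diagram $D\to\Phi$, that is, one inducing immersions on links. With the pulled back metric, the angles at the interior points of $D$ lie in $\varepsilon\Z$ and are $\geq2\pi$, so $D$ is $\mathrm{CAT}(0)$. Along a geodesic side the angles are $\geq\pi$. An interior point is \emph{singular} if its angle is $>2\pi$, and a point interior to a side is \emph{singular} if its angle is $>\pi$. By Remark~\ref{rem:links}, convex Euclidean subsets of $D$ embed isometrically in $\Phi$.

We use the following criterion \cite[Prop~3.1]{Bow}. A connected graph is hyperbolic if there are a constant $h$ and connected subgraphs $\mathcal L(x,y)\ni x,y$, for all vertices $x,y$, such that $\mathcal L(x,y)$ has diameter $\leq h$ whenever $d(x,y)\leq1$, and $\mathcal L(x,y)$ lies in the $h$-neighbourhood of $\mathcal L(x,z)\cup\mathcal L(z,y)$ for all $x,y,z$. For example, coning off any family of subtrees of a tree gives a hyperbolic graph.

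\begin{prop}
\label{prop:hyp}
The graph $\widehat\Phi$ is hyperbolic.
\end{prop}

\begin{proof}
Replace the cones by complete graphs, and let $\mathcal L(x,y)$ be the $1$-skeleton of the smallest subcomplex of $\Phi$ containing the geodesic $[x,y]$. The first condition holds since the coned off subcomplexes are convex. For the second, consider a geodesic triangle in $\Phi$. After removing the overlaps of its sides, we can assume that it is embedded and bounds a reduced diagram $D$. By the Gauss--Bonnet formula, $D$ has at most $\pi/\varepsilon$ interior singular points.

Let $\gamma$ be a side of $D$, and let $Z$ be the union of the other two sides and the interior singular points. From any $x\in\gamma$ that is not a vertex, shoot a geodesic $c$ perpendicular to $\gamma$, until the first time $t$ with $d(c(t),Z)=t$. We have $d(c(t),\gamma)=t$, so the ball of radius $t$ about $c(t)$ is a Euclidean disc. It contains $x$ and meets $Z$. By Proposition~\ref{prop:disc}, $\gamma$ lies in a bounded neighbourhood of $Z$ in $\widehat\Phi$. A subpath of $\gamma$ that is far from the other two sides is thus covered by boundedly many bounded sets, and so it is bounded.
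\end{proof}

In Section~\ref{sec:proj} we will need the following relative diagrams.

\begin{lem}
\label{lem:quad}
Let $C$ be a standard tree or an exotic region. Let $[x,y]$ be a geodesic disjoint from $C$ whose endpoints have distinct projections $\bar x,\bar y$ to $C$. Then there is a reduced diagram $D$, homeomorphic to a disc, with four sides: the \emph{top} in $[x,y]$, two \emph{lateral} sides in $[\bar x,x]$ and $[\bar y,y]$, and the \emph{base} $\beta$, which is a path in $C$ from $\bar x$ to $\bar y$. Moreover,
\begin{enumerate}[(i)]
\item no triangle of $D$ with an edge in $\beta$ is mapped into $C$,
\item the angles lie in $[\pi,2\pi)$ along $\beta$, and in $[\frac\pi2,\frac{3\pi}2)$ at $\bar x,\bar y$,
\item there are boundedly many singular points in the interior of $D$ and on $\beta$, and also on the top if $[x,y]\subset M$.
\end{enumerate}
\end{lem}

\begin{proof}
The geodesics $[\bar x,x],[\bar y,y]$ are disjoint. Removing their overlaps with $[x,y]$ gives an embedded arc meeting $C$ only in its endpoints. Subdivide $\Phi$ to make this arc an edge-path. Choose $\beta$ and $D$ so that $D$ has the fewest triangles, and then the fewest edges. Then $D$ is reduced and satisfies (i). It is a disc, since a cut point would cut off a subdiagram bounded by a subpath of $\beta$.

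If an angle along $\beta$ were $<\pi$, then by the convexity of $C$ the triangles at that point would be mapped into $C$, contradicting (i). The angles at $\bar x,\bar y$ are $\geq\frac\pi2$ since these points are projections. By the Gauss--Bonnet formula, the total excess of the angles, over $2\pi$ in the interior, over $\pi$ along the sides, and over $\frac\pi2$ at $\bar x,\bar y$, is $<\pi$. This gives (ii). By (i), $\beta$ lies in the original $1$-skeleton of $\Phi$, so its angles are in $\varepsilon\Z$. The same holds for the top if it lies in $M$. This gives (iii).
\end{proof}

If $C$ is a standard tree, then by (ii) the path $\beta$ does not backtrack, so $\beta=[\bar x,\bar y]$.

\section{Commutation graph}
\label{sec:graph}

Let $\V$ be the set of all dihedral vertices with label $\geq3$, all standard trees, and all exotic regions. Each $v\in\V$ is a convex subcomplex of $\Phi$ equal to $\Min(z_v^k)$ for all $k\neq0$, and its stabiliser $G_v$ is the centraliser of $z_v^k$. The \emph{commutation graph} $\Gamma$ has vertex set $\V$, where distinct $v,w$ are adjacent if $z_v$ and $z_w$ commute.

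\begin{lem}
\label{lem:edges}
The edges of $\Gamma$ join:
\begin{enumerate}[(a)]
\item a dihedral vertex and a standard tree containing it,
\item two standard trees meeting at a vertex with label $2$,
\item an exotic region $Y\times\R$ and the standard tree containing $\{y\}\times\R$, for a vertex $y$ of $Y$,
\item an exotic region $Y\times\R$ and the exotic region with direction $\xi_\lambda$ containing $\lambda\times\R$, for a uniform line $\lambda\subset Y$.
\end{enumerate}
There are finitely many orbits of edges, and for each edge $vw$ the group $\langle z_v,z_w\rangle\cong\Z^2$ has finite index in $G_v\cap G_w$. The graph $\Gamma$ has no triangles, and each of its components has at least two edges.
\end{lem}

\begin{proof}
The element $z_v$ commutes with $z_p$ if and only if it fixes $p$, which gives (a). Commuting $z_T,z_{T'}$ have a common fixed point, which gives (b) by Lemma~\ref{lem:dihedral}(i). If $z_T\in G_E$, then, being elliptic, it fixes a point of $E$ and thus a vertical line. This gives (c).

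Suppose that $z_{E'}\in G_E$ for an exotic region $E'\neq E$. The axes of $z_{E'}$ are not parallel to the vertical lines of $E$, so $z_{E'}$ has an axis $\lambda$ in $Y$. It translates $\lambda\times\R$, and so this plane lies in $E'$. Hence the mirrors that are vertical in $E$ have exponent $1$ in the direction of $E'$. Thus $\lambda$ is uniform and this direction is $\xi_\lambda$. Conversely, for $\lambda$ uniform, the region $E'$ in (d) exists by Lemma~\ref{lem:recognise}. The elements $z_E,z_{E'}$ commute, since both translate $\lambda\times\R$.

The assertions on orbits and stabilisers follow from this list and Lemmas~\ref{lem:dihedral}(i) and~\ref{lem:zE}. For a neighbour $w$ of $E$, let $Y_w\subset Y$ be the corresponding vertex or uniform line. Then $z_w$ preserves $Y_{w'}$ only for $w'=w$, so $E$ lies in no triangle. Neither does a dihedral vertex, by Lemma~\ref{lem:dihedral}(i). Three pairwise adjacent standard trees would share a vertex with label $2$, which is impossible. Finally, dihedral vertices and exotic regions have infinitely many neighbours, so the last assertion follows from (a), (b) and our assumptions on the defining graph.
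\end{proof}

\begin{lem}
\label{lem:intersect}
Let $E$ be an exotic region and let $v\neq E$ be non-adjacent to $E$. Then $H=G_E\cap G_v$ is virtually contained in $\langle z_w\rangle$ for some neighbour $w$ of $E$.
\end{lem}

\begin{proof}
Let $1\neq h\in H$. Suppose first that $h$ fixes a point $y\in Y$. If $\{y\}\times \R$ were an axis of $h$, then $z_v$ would preserve the union $E$ of the lines parallel to it, and so $v$ would be adjacent to $E$. Thus $h$ fixes this line, and $h\in\langle z_T\rangle$ for a neighbour $T$ of $E$.

Suppose now that $h$ has an axis $\lambda\subset Y$, and hence translates $\Pi=\lambda\times\R$. If $\Min(h)=\Pi$, then $z_v$ preserves $\Pi$. A power of $z_v$ then translates $\Pi$ and commutes with $z_E$, which is again excluded. So $h$ has an axis outside $\Pi$. Its projection $\ell$ to $\Pi$ is an axis, and is standard by Lemma~\ref{lem:branch}. By Proposition~\ref{prop:coherent} and periodicity, $\ell$ is coherent. By Remark~\ref{rem:uniform}, $\lambda=Y_w$ is uniform and $\ell$ is parallel to $\xi_\lambda$. Thus $h$ has a power in $\langle z_w\rangle$.

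The neighbour $w$ obtained in this way does not depend on $h$. Otherwise $H$ would contain $z_w^nz_{w'}^n$ with $w\neq w'$ and $n$ large. This element has an axis in $Y$. The axis has a large exponent at $Y_w$ if $Y_w$ is a vertex, and a long overlap with $Y_w$ if $Y_w$ is a line, and similarly for $w'$. So it is not uniform, contradicting the previous paragraph. Hence each element of $H$ commutes with a nontrivial power of $z_w$. Thus $H\subset G_E\cap G_w$, and we conclude by Lemma~\ref{lem:edges}.
\end{proof}

\begin{lem}
\label{lem:squares}
The vertices of any $4$-cycle in $\Gamma$ are standard trees, and they contain the four sides of a rectangle tiled by squares.
\end{lem}

\begin{proof}
An exotic region lies in no $4$-cycle by Lemma~\ref{lem:intersect}. If $p,T,v,T'$ is a $4$-cycle, then $z_v$ fixes $T\cap T'=p$, which gives a triangle. Thus we have four standard trees. They form a geodesic quadrilateral with four right angles, which spans a flat rectangle $P$ by \cite[Thm~II.2.11]{BH}. By Lemma~\ref{lem:tiled}, $P$ is tiled.

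Suppose that the tiles are triangles. Attach to each side of $P$ a copy $z_T^{\pm1}P$, where $T$ is the tree containing that side. The elements used at adjacent sides commute, and their products give four more copies filling in the corners. This defines a patch over $P$, in which we can co-orient the sides of $P$ at will by choosing the signs. This contradicts Lemma~\ref{lem:saddle}.
\end{proof}

For $U\subset\V$, let $U^\perp$ be the set of vertices adjacent to all the elements of $U$.

\begin{defin}
A \emph{domain} is a singleton in $\V$, or a nonempty set of the form $U^\perp$ with $U\neq\emptyset$. A domain $U$ is \emph{square} if $|U|,|U^\perp|\geq2$.
\end{defin}

No two elements of a domain are adjacent, and nonempty intersections of domains are domains. A domain that is not square has the form $\{v\}$ or $v^\perp$. For $I\subset S$, let $A_I=\langle I\rangle$ and $U_I=\{gT_s: g\in A_I,s\in I\}$.

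\begin{lem}
\label{lem:domains}
If $U$ is a square domain, then up to the action of $G$ we have $U=U_I$ and $U^\perp=U_J$, where $m_{st}=2$ for all $s\in I,t\in J$.
\end{lem}

\begin{proof}
Consider the rectangle of $T_1,T_2\in U$ and $T_3,T_4\in U^\perp$. Its mirrors are standard. Those parallel to the side in $T_1$ lie in the trees crossing $T_3$ between $T_1$ and $T_2$. These trees do not depend on $T_4$, so they belong to $U^{\perp\perp}=U$. Similarly, the other mirrors lie in trees of $U^\perp$. Thus there is a tile, which we can assume to have centre $1$, whose sides lie alternately in trees of $U$ and $U^\perp$. Let $I=\{s: T_s\in U\}$ and $J=\{t: T_t\in U^\perp\}$, so that $|I|,|J|\geq 2$. Since $A_I$ fixes $U^\perp$ pointwise, it preserves $U$, and so $U_I\subset U$.

Conversely, take $s\in I$, distinct $t,t'\in J$, and $T\in U-\{T_s\}$. The rectangle of $T_s,T,T_t,T_{t'}$ is a single row of tiles, the first of which has its centre in $\langle s\rangle$. If one of the tiles has centre $g\in A_I$, then its far side lies in some $gT_r\in U$. Hence $r\in I$, and the next centre lies in $g\langle r\rangle\subset A_I$. By induction, $T\in U_I$. The argument for $U^\perp$ is the same.
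\end{proof}

By two-dimensionality, all the labels within $I$ and within $J$ are infinite. The cosets in $A_I\times A_J$ with types contained in $I\cup J$ span a product of two trees, which is convex in $\Phi$ by Remark~\ref{rem:links}. We call its translates \emph{square regions}. Each standard tree meeting this product belongs to $U_I\cup U_J$.

\begin{rem}
\label{rem:finite}
Lemma~\ref{lem:domains} has the following consequences.
\begin{enumerate}[(i)]
\item For each edge $vw$ there are boundedly many domains $U$ with $v\in U\subset w^\perp$. Indeed, a square one equals $gU_I$, for any $g$ in the coset $v\cap w$. In particular, chains of domains have bounded length and fall into finitely many orbits.
\item For $v\neq v'$, the group $G_v\cap G_{v'}$ has finitely many orbits on $\{v,v'\}^\perp$. Indeed, if this set has at least two elements, then up to translation it is $U_J$, and $A_J\subset G_v\cap G_{v'}$.
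\end{enumerate}
\end{rem}

\section{Projections}
\label{sec:proj}

Fix a finite set of representatives of the orbits of edges of $\Gamma$. For an edge $vw$, let $P_{vw}\subset G$ be the set of elements mapping one of these representatives to $vw$. It is a finite union of $\langle z_v,z_w\rangle$-orbits, and each element of $G$ lies in boundedly many $P_{vw}$. For a domain $V$, let $P_V$ be the union of the $P_{vw}$ over $v\in V,w\in V^\perp$. We write $P_v,\pi_v$ for $P_{\{v\}},\pi_{\{v\}}$.

\begin{prop}
\label{prop:proj}
Let $U$ be a domain or $U=\V$. There are a hyperbolic graph $H_U$ and a coarsely Lipschitz map $\pi_U\colon G\to H_U$ with the following properties.
\begin{enumerate}[(i)]
\item If $V$ is a domain with $U\not\subset V$ and $U\not\subset V^\perp$, then $\pi_U(P_V)$ has bounded diameter.
\item If $U=\{v\}$, then $H_U=\R$, the map $\pi_v$ is unbounded on $\langle z_v\rangle$, and the functions $\pi_v\circ g-\pi_v$, for $g\in G_v$, have bounded oscillation.
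\item If $|U|\geq2$, then $\pi_U$ is equivariant under a finitely generated subgroup $N_U\subset G$ preserving $U$, with finitely many orbits on $U$ and on the edges of $H_U$. The stabiliser in $N_U$ of each vertex of $H_U$ preserves a domain properly contained in $U$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat one $U$ in each orbit. Define the \emph{support} $Q\subset\Phi$ of $V$ to be $v$ if $V=\{v\}$ or if $V=v^\perp$ is not a singleton, and to be the corresponding square region if $V$ is square. Say that a centre is \emph{attached} to $Q$ if it is adjacent to $Q$ (for $Q$ a vertex), adjacent to a cyclic vertex of $Q$ (for $Q$ a tree), or contained in $Q$ (for $Q$ a region). There are finitely many orbits of triples $(V,v,w)$ with $v\in V,w\in V^\perp$, and $\langle z_v,z_w\rangle$ preserves $Q$. So each element of $P_V$ is at bounded word distance from an attached centre. Thus for (i) it suffices to bound $\pi_U$ on the attached centres.

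\smallskip
\noindent\textbf{Case 0.} $U=\V$.
\smallskip

Take $H_U=\widehat\Phi$ and $N_U=G$. Each support is bounded in $\widehat\Phi$. For a square region this holds because every tree of $V$ meets every tree of $V^\perp$.

\smallskip
\noindent\textbf{Case 1.} $U=\{p\}$ or $U=p^\perp$, for a dihedral vertex $p$.
\smallskip

Map $g$ to the direction of $[p,g]$ in $L_p$, and compose with $\rho$ or with $L_p\to F_p$, respectively. Take $N_U=G_p$. The endpoints of a geodesic avoiding $p$ have directions at distance $<\pi$. Hence the maps are coarsely Lipschitz, and (i) holds if $p\notin Q$. If $p\in Q$, then either $Q$ is an exotic region, whose link at $p$ has diameter $\pi$, or $Q$ is a standard tree. In the latter case $U=p^\perp$, and all the directions of $Q$ give one vertex of $F_p$. The rest follows from Lemma~\ref{lem:dihedral}.

\smallskip
\noindent\textbf{Case 2.} $U=\{T\}$, for a standard tree $T$.
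\smallskip

We first define a function $\chi$, with $\chi\circ z_T=\chi+1$, on the directions at the points of $T$ that are not tangent to $T$. A cyclic vertex $e\in T$ is a $\langle z_T\rangle$-orbit of centres, so it carries such a function, unique up to a constant. We use it on the directions, at $e$ and along the open edges of $T$ at $e$, that point into the chambers of these centres. At a vertex $p\in T$ with label $2$, the non-tangent directions form one $\langle z_T\rangle$-orbit of open stars, and we make $\chi$ constant on each. If $p$ has label $\geq3$, we use $\chi_p$, extended to be constant on the edges of $L_p$ with an endpoint tangent to $T$, and linear on the others. Since $T$ is a tree, we can choose the additive constants so that these functions agree on the chambers along each edge of $T$. Then $\chi$ is canonical up to one constant, so $\chi\circ g-\chi$ is constant for each $g\in G_T$.

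Suppose that a geodesic in $T$ passes through a dihedral vertex $p$, and that its two directions are at distance exactly $\pi$ in $L_p$. By Remark~\ref{rem:links}, the paths of length $\pi$ from the first to the second form one $\langle z_T\rangle$-orbit. The \emph{weight} of this passage is the increment of $\chi$ along any of them. Other passages have weight $0$. Let $\omega(a,b)$ be the sum of the weights along $[a,b]\subset T$. Weights are bounded, $G_T$-invariant and antisymmetric, so $\omega(a,b)+\omega(b,c)-\omega(a,c)$ is bounded. Fix $o\in T$. For $x\in\Phi-T$, with projection $\bar x\in T$ and with $\nu(x)$ the direction of $[\bar x,x]$ at $\bar x$, put
$$\pi_T(x)=\chi(\nu(x))-\omega(o,\bar x).$$
Then $\pi_T\circ z_T=\pi_T+1$, and (ii) holds.

\smallskip
\noindent\emph{Claim. If $[x,y]$ is disjoint from $T$, then $\pi_T(x)-\pi_T(y)$ is bounded.}
\smallskip

If $\bar x=\bar y$, then $\nu(x),\nu(y)$ are joined in the link by a path of length $<\pi$. This path avoids the directions of $T$, which are at distance $\geq\frac\pi2$ from both its endpoints. So $\chi$ has bounded increment along it. If $\bar x\neq\bar y$, take the diagram of Lemma~\ref{lem:quad}. Distinct directions of $T$ are at distance $\geq\pi$. Thus by Lemma~\ref{lem:quad}(ii), the interiors of the links of $D$ along the base avoid them. Follow $\chi$ along these links from $\nu(x)$ to $\nu(y)$. It changes only at dihedral vertices, and always by a bounded amount. At a non-singular vertex interior to the base it changes exactly by the weight. The Claim follows from Lemma~\ref{lem:quad}(iii).

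\smallskip
The geodesic $[g,gs]$ meets $T$ only if $gs=z_Tg$, so $\pi_T$ is coarsely Lipschitz on $G$. The Claim also gives (i) when $Q$ is disjoint from $T$. Since $T\notin V\cup V^\perp$, two possibilities remain.

First, $Q$ can be a standard tree meeting $T$ at a vertex $p$ with label $\geq3$. By the Claim, it suffices to consider points $x\in Q-\{p\}$ very close to $p$. Then $[\bar x,x]$ lies in a conical neighbourhood of $p$, and $\pi_T(x)$ is at bounded distance from $\chi_p(Q)-\omega(o,p)$.

Second, $Q$ can be an exotic region not adjacent to $T$. Two centres of $Q$ lie in a plane $\Pi=\lambda\times\R$. The convex set $T\cap\Pi$ is empty, or a point, or lies in a non-vertical mirror, which has exponent $\pm1$. Hence the centres are joined by at most three geodesics, each of which is disjoint from $T$ or has the form $[g,gs^{\pm1}]$.

\smallskip
\noindent\textbf{Case 3.} $U\subset T^\perp$ for a standard tree $T$, and $|U|\geq2$.
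\smallskip

For $w\in T^\perp$ the intersection $T\cap w$ is a dihedral vertex, or a line if $w$ is exotic. Each dihedral vertex of $T$ equals $T\cap w$ for exactly one $w\in T^\perp$. For a domain $U'\subset T^\perp$, let $\Theta_{U'}\subset T$ be the convex hull of the $T\cap w$ over $w\in U'$. If $U'=U_I$ is square, then $A_I$ acts cocompactly on $\Theta_{U'}$, and the dihedral vertices of $\Theta_{U'}$ are exactly these $T\cap w$, all with label $2$.

Let $H_U$ be $\Theta_U$ with cones over the $\Theta_{U'}$ for all domains $U'\subsetneq U$. Let $\pi_U$ be the projection to $T$ followed by the projection to $\Theta_U$. Take $N_U=G_T$ if $U=T^\perp$. Otherwise $U=U_I$ is square, and we take $N_U=A_I$. Then (iii) follows from Remark~\ref{rem:finite}(i).

Call a segment $\sigma\subset T$ \emph{small} if its projection to $\Theta_U$ is bounded in $H_U$. Short segments are small, and so are the following ones.
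\begin{enumerate}[(a)]
\item \emph{Coherent segments.} Such a segment lies in $T\cap w$ for an exotic $w\in T^\perp$. Either $w\in U$, or $U$ is square and then $\sigma\cap\Theta_U$ is short.
\item \emph{Segments each of whose dihedral vertices is $T\cap w$ for a tree $w\in T^\perp$ lying in $V\cup V^\perp$.} These $w$ are pairwise non-adjacent, so they all lie in the same $V'\in\{V,V^\perp\}$. The dihedral vertices of $\sigma\cap\Theta_U$, if any, lie in $\Theta_{U\cap V'}$, and $U\cap V'\neq U$.
\end{enumerate}

We can assume that $Q$ is not a vertex, and we have $Q\neq T$. Any two centres attached to $Q$ are at bounded distance in $\Phi$ from the endpoints of a concatenation of two geodesics in $Q\cap M$. So it suffices to show that the projections to $T$ of the endpoints of a geodesic $\gamma\subset Q\cap M$ are joined by boundedly many small segments. The segment $\gamma\cap T$ is at most a point if $Q$ is a tree, and it is as in (b) if $Q$ is a square region. If $Q$ is exotic, we apply Proposition~\ref{prop:coherent} and (a). Thus, by continuity, we can assume that $\gamma$ is disjoint from $T$.

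Take the diagram $D$ of Lemma~\ref{lem:quad}. Cut its base at the projections, in the $\mathrm{CAT}(0)$ metric of $D$, of the singular points listed in Lemma~\ref{lem:quad}(iii). Let $\sigma$ be one of the boundedly many resulting segments. The lateral sides project to the endpoints of the base. Hence the geodesics perpendicular to the interior of $\sigma$ reach the top without meeting a singular point. They sweep out a flat trapezoid $R$ with base $\sigma$ and top in $\gamma$. After cutting off parts over short end segments of $\sigma$, Lemma~\ref{lem:tiled} shows that $R$ is a part of a tessellation, with base and top in mirrors.

Suppose that the tessellation is square. If $Q$ is exotic, then $\sigma$ is short, since the top contains no vertex with label $\geq3$. Otherwise, the mirrors perpendicular to $\sigma$ are standard and meet $Q$ at vertices with label $2$. Their trees belong to $V\cup V^\perp$, so $\sigma$ is as in (b).

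Suppose that the tessellation is triangular. After shortening $\sigma$ once more, we claim that there is a patch over the rectangle $\Omega\subset R$ with side $\sigma$ spanning the adjacent band. Below $\sigma$ we use the tiles of $z_TR$. Above $\Omega$ we use the tiles of $R$, unless the top of $R$ is the top of $\Omega$. In that case, if $Q$ is not exotic, then the top lies in a standard tree $T'$ and we use $z_{T'}R$. If $Q$ is exotic, then the top lies in a plane $\Pi\subset Q$. By Remark~\ref{rem:links}, if $R$ shares a triangle along the top with one half of $\Pi$, then it shares all of them. So one of the two halves shares none, and we use that half. This justifies the claim, and we conclude by Proposition~\ref{prop:coherent} and (a).

\smallskip
\noindent\textbf{Case 4.} $U=\{E\}$ or $U=E^\perp$, for an exotic region $E=Y\times\R$.
\smallskip

Let $(y,\eta)\in Y\times\R$ be the projection of $x\in\Phi$ to $E$, with $\R$ oriented by $\xi$. Let $H_{E^\perp}$ be $Y$ with cones over the uniform lines, $N_{E^\perp}=G_E$, and $\pi_{E^\perp}(x)=y$. Fix $o\in Y$, and let $n(y)$ be the sum of the signs of the exponents along $[o,y]$. Put
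$$\pi_E(x)=\eta-n(y)\,l\cot\tfrac\pi m,$$
where $l$ is the edge length of $Y$ and $m$ is the largest label in $E$. Both maps are coarsely Lipschitz, and (ii) and (iii) are immediate.

By Remark~\ref{rem:uniform}, both maps are bounded on non-vertical coherent segments in $E$. By Proposition~\ref{prop:coherent}, they are bounded on all non-vertical standard segments in $E$. Consider a geodesic disjoint from $E$. By Lemmas~\ref{lem:quad} and~\ref{lem:branch}, the projections of its endpoints are joined by boundedly many segments, each short or non-vertical and standard. So both maps are bounded on such a geodesic as well. For (i), it remains to bound $\pi_U$ on geodesics $\gamma\subset Q\cap E$.

If $Q$ is a standard tree, we are done unless $\gamma$ is vertical. In that case $Q$ is adjacent to $E$, so $U=E^\perp$, and $\pi_U(\gamma)$ is a point. If $Q$ is a square region, then the types of its vertices omit one of the three generators appearing in $E$. In a plane of $E$, the vertices with such types span a subcomplex with bounded components, and so $\gamma$ is short.

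Finally, let $Q\neq E$ be an exotic region. Call a point \emph{shared} if it lies in a chamber whose centre is in $Q\cap E$. If $\gamma\not\subset M$, or if $\gamma$ lies in a vertical mirror of $E$, then all the points of $\gamma$ are shared. Otherwise, consider a vertex at which $\gamma$ passes from one standard tree to another. By Lemma~\ref{lem:monotone}, there are only two paths of length $\pi$ between the directions of $\gamma$. Both are tangent to $Q$ and to $E$, so this vertex is shared. Thus $\gamma$ consists of at most two non-vertical standard segments and a segment with shared endpoints. It remains to bound $\pi_U$ on the centres of $Q\cap E$.

The centres of each of $E,Q$ form finitely many right cosets of its stabiliser, so the centres of $Q\cap E$ form finitely many orbits of $H=G_E\cap G_Q$. Moreover, there are finitely many orbits of pairs $(E,Q)$ with a common centre. If $Q$ is adjacent to $E$, then $U=E^\perp$ and $H$ preserves a uniform line. Otherwise, by Lemma~\ref{lem:intersect}, a finite index subgroup of $H$ fixes a point of $E$ or preserves a non-vertical coherent line. In all cases $\pi_U$ is bounded on $H$-orbits.
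\end{proof}

\section{Hierarchy}
\label{sec:hier}

Let $X$ be a flag complex and let $W$ be a graph whose vertices are the maximal simplices of $X$. Let $X^{+W}$ be obtained from the $1$-skeleton of $X$ by joining any two vertices that lie in $W$-adjacent maximal simplices. For a non-maximal simplex $\Delta$, possibly empty, let $\mathcal C(\Delta)\subset X^{+W}$ be the subgraph induced on the vertices of $\Lk(\Delta)$. Let $Y_\Delta\subset X^{+W}$ be the subgraph induced on the vertices that lie in no simplex with link $\Lk(\Delta)$.

\begin{thm}[{\cite[Def~1.8, Thm~1.18 and Rm~1.19]{BHMS}}]
\label{thm:criterion}
Suppose that there is $\delta$ such that for all non-maximal simplices $\Delta,\Delta'$ the following hold.
\begin{enumerate}[(1)]
\item Strictly increasing chains of links of simplices have length $\leq\delta$.
\item $\mathcal C(\Delta)$ is $\delta$-hyperbolic and $(\delta,\delta)$-quasi-isometrically embedded in $Y_\Delta$.
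\item Suppose that some $\Delta''$ with $\mathrm{diam}\,\mathcal C(\Delta'')\geq\delta$ satisfies $\Lk(\Delta'')\subset\Lk(\Delta)\cap\Lk(\Delta')$. Then there is a simplex $\Sigma\supset\Delta$ with $\Lk(\Delta'')\subset\Lk(\Sigma)\subset\Lk(\Delta')$ for all such $\Delta''$.
\item If distinct non-adjacent vertices of $\Lk(\Delta)$ lie in $W$-adjacent maximal simplices, then they lie in $W$-adjacent maximal simplices containing $\Delta$.
\end{enumerate}
Suppose that a group acts on $X$ with finitely many orbits of links, and that this induces a metrically proper and cobounded action on $W$. Then it is a hierarchically hyperbolic group, with maximal hyperbolic space $\mathcal C(\emptyset)=X^{+W}$.
\end{thm}

We first construct $X$. A \emph{point over} $v\in\V$ is a pair $x=(v,g)$ with $g\in G$. We put $x^\perp=v^\perp$. Consider the poset of points and domains, where domains are ordered by inclusion and a point over $v$ is below each domain containing $v$. Let $\mathcal O$ be the set of pairs $(\alpha,\beta)$ of elements of this poset with $\beta=\alpha^\perp$ or $\alpha=\beta^\perp$. We set $(\alpha,\beta)\leq(\alpha',\beta')$ if $\alpha\leq\alpha'$ and $\beta\geq\beta'$. The involution $u\mapsto\bar u$ interchanging the coordinates reverses the order. The vertices of $X$ are the unordered pairs $\{\alpha,\alpha^\perp\}$, and its simplices are the images of the chains in $\mathcal O$.

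Let $\Lambda(\alpha)\subset X$ be the subcomplex spanned by the $\{\alpha',\alpha'^\perp\}$ with $\alpha'<\alpha$. It is empty if $\alpha$ is a point. We put $\Lambda(\V)=X$.

\begin{lem}
\label{lem:X}
The complex $X$ is flag. Each maximal simplex involves exactly two points, which lie over adjacent vertices of $\Gamma$. Let $\Delta$ be the image of a chain $u_1<\cdots<u_k$, let $\alpha$ be the first coordinate of $u_1$, and let $\beta$ be the second coordinate of $u_k$. Then
$$\Lk(\Delta)=\Lambda(\alpha)*\Xi*\Lambda(\beta),$$
where $\Xi$ has boundedly many vertices, none involving a point.
\end{lem}

\begin{proof}
We claim that if $u',u''$ are comparable with $u$, then $u'$ is not comparable with $\bar u''$. Otherwise, after replacing points by the singletons under them, there is $v\in \V$ in both the first coordinate of $u'$ and the second coordinate of $u''$. If $u$ lies between $u'$ and $u''$, then $v$ lies in both coordinates of $u$, or of $u'$ and $u''$, which is impossible. If $u',u''\leq u$, then $v$ is adjacent to the elements of the first coordinate of $u''$, and so the first coordinate of $u$ contains an edge, which is also impossible. The case $u',u''\geq u$ is symmetric.

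By the claim, any set of pairwise adjacent vertices of $X$ lifts to a chain, uniquely up to the involution. Thus $X$ is flag, and $\Lk(\Delta)$ is spanned by the remaining elements of $\mathcal O$ comparable with all the $u_i$. Each chain lies in an interval from $(x,x^\perp)$ to $(y^\perp,y)$, for points $x,y$ over adjacent vertices. Such intervals have bounded size by Remark~\ref{rem:finite}(i).

Let $(\alpha',\beta')<u_1$. If $\beta'\neq\alpha'^\perp$, then $\beta'$ is a singleton $\{w\}$ or a point over $w$. The same then holds for the second coordinate of $u_1$, and so $\alpha'=w^\perp=\alpha$. Hence $(\alpha',\beta')$ lies in $\Lambda(\alpha)$ or has first coordinate $\alpha$. The situation above $u_k$ is symmetric. So all the vertices of $\Lk(\Delta)$ outside $\Lambda(\alpha)$ and $\Lambda(\beta)$ lie in the interval from $(\alpha,\alpha^\perp)$ to $(\beta^\perp,\beta)$, as desired.
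\end{proof}

We now construct $W$. By Proposition~\ref{prop:proj}(ii), there is a homogeneous quasimorphism $\phi_v$ on $G_v$ such that $\pi_v(gh)-\pi_v(h)-\phi_v(g)$ is bounded, and $\phi_v(z_v)\neq0$. Let $vw$ be an edge. If $w$ has a neighbour $v'\neq v$, then $z_w$ preserves $P_{v'}$, on which $\pi_v$ is bounded, and so $\phi_v(z_w)=0$. By Lemma~\ref{lem:edges}, at least one of $\phi_v(z_w),\phi_w(z_v)$ thus vanishes. Since $\phi_v,\phi_w$ are homomorphisms on $\langle z_v,z_w\rangle$, the map
$$(\pi_v,\pi_w)\colon P_{vw}\to\R^2$$
is a quasi-isometry.

We take the $\pi_v$ to be translates of the ones chosen for orbit representatives. Then the family of pseudometrics $d_v(h,h')=\sup_{g\in G_v}|\pi_v(gh)-\pi_v(gh')|$ is $G$-invariant, and $d_v(h,h')$ differs from $|\pi_v(h)-\pi_v(h')|$ by a bounded amount. For points $x=(v,g)$ and $y=(w,h)$ over adjacent vertices, let
$$f(x,y)=\{k\in P_{vw}: d_v(k,g)\leq C,\ d_w(k,h)\leq C\},$$
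with $C$ so large that these sets are nonempty. They have bounded diameter, and depend coarsely Lipschitz on $\pi_v(g),\pi_w(h)$. We write $\pi_v(x)=\pi_v(g)$.

Fix a large $R$, to be specified below. Points $x,x'$ are \emph{near} if $d(f(x,y),f(x',y'))\leq R$ for some $y,y'$. Distinct maximal simplices with points $x,y$ and $x',y'$ are adjacent in $W$ if
\begin{itemize}
\item $d(f(x,y),f(x',y'))\leq R$, or
\item they have one point in common, and their other points are near.
\end{itemize}

\begin{lem}
\label{lem:W}
The map $f\colon W\to G$ is coarsely Lipschitz.
\end{lem}

\begin{proof}
Let $x,x'$ be near points over $v,v'$, and let $y$ be a point over $w\in\{v,v'\}^\perp$. We need to bound $d(f(x,y),f(x',y))$ in terms of $R$. If $v=v'$, this follows since $|\pi_v(x)-\pi_v(x')|$ is bounded.

Suppose $v\neq v'$. Since $d(P_v,P_{v'})\leq R$, there are finitely many possibilities for the orbit of $(v,v')$, and by Remark~\ref{rem:finite}(ii) also for the orbit of $(v,v',w)$. So we can fix this triple, together with $k\in P_{vw}$ and $k'\in P_{v'w}$. The number $\pi_v(x)$ is close to the bounded set $\pi_v(P_{v'})$, hence to $\pi_v(k)$. Similarly $\pi_{v'}(x')$ is close to $\pi_{v'}(k')$. Choose $n$ with $\pi_w(z_w^nk)$ close to $\pi_w(y)$. Since $\phi_v(z_w)=\phi_{v'}(z_w)=0$, the sets $f(x,y)$ and $f(x',y)$ are close to $z_w^nk$ and $z_w^nk'$, which are at distance $d(k,k')$.
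\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Free products of hierarchically hyperbolic groups are hierarchically hyperbolic \cite[Thm~9.1]{BHS2}. So are $\Z$, $\Z^2$, and the groups $A_{st}$ with $3\leq m_{st}<\infty$ \cite[Thm~A]{HMS}. Thus we can keep our standing assumptions. We verify the hypotheses of Theorem~\ref{thm:criterion}.

\smallskip
\noindent\textbf{Step 1.} \emph{The action.}
\smallskip

Since $f$ is equivariant, the action on $W$ is metrically proper by Lemma~\ref{lem:W}. Fix a vertex $\sigma_0$ of $W$. For each vertex $\sigma$, the set $f(\sigma)$ meets some $f(g\sigma_0)$, so $\sigma$ is equal or adjacent to $g\sigma_0$. For $R$ large, $\sigma_0$ is equal or adjacent to $s\sigma_0$ for all $s\in S$. Hence $W$ is connected and the action is cobounded. The link of a simplex does not change if we replace one of its points by another point over the same vertex. So there are finitely many orbits of links, by Lemma~\ref{lem:edges} and Remark~\ref{rem:finite}(i).

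\smallskip
\noindent\textbf{Step 2.} \emph{Condition (2).}
\smallskip

If $\Lk(\Delta)$ is a nontrivial join, then $\mathcal C(\Delta)$ has diameter $\leq2$. If $\Lk(\Delta)=\Xi$, then all the maximal simplices containing $\Delta$ have the same points, so $\mathcal C(\Delta)$ is complete. By Lemma~\ref{lem:X}, in the remaining cases $\Lk(\Delta)=\Lambda(U)$, where $U$ is a domain or $U=\V$.

For a vertex $u$ of $Y_\Delta$, let $r(u)$ be the union of the $\pi_U(f(\sigma))$ over the maximal simplices $\sigma\ni u$. We claim that $r(u)$ is bounded. Write $u=\{\alpha,\alpha^\perp\}$. If we had $U\leq\alpha$ or $U\leq\alpha^\perp$, then $u$ would have a lift $\geq(U,U^\perp)$. This lift would lie in a chain that is maximal among those starting with $(U,U^\perp)$. Such a chain has link $\Lambda(U)$, contradicting $u\in Y_\Delta$. Now if $\alpha$ is a domain, then $f(\sigma)\subset P_\alpha$, and the claim follows from Proposition~\ref{prop:proj}(i). If $\alpha$ is a point over $v$, then $f(\sigma)\subset P_v$, and the same applies unless $U=\{v\}$. In that case $r(u)$ is close to $\pi_v(\alpha)$ by the definition of $f$.

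By the claim and Lemma~\ref{lem:W}, the map $r\colon Y_\Delta\to H_U$ is coarsely Lipschitz. So it suffices to show that its restriction to $\mathcal C(\Delta)$ is a quasi-isometry. If $U=\{v\}$, then the vertices of $\mathcal C(\Delta)$ are the points over $v$. Their images are coarsely dense in $\R$, and for $R$ large any two with images within a prescribed distance are adjacent. This suffices.

Suppose $|U|\geq2$. By Proposition~\ref{prop:proj}(iii), there is a connected $N_U$-invariant graph with vertex set $U$ and finitely many orbits of edges. For $R$ large, $v\mapsto\{\{v\},v^\perp\}$ maps this graph into $\mathcal C(\Delta)$, with $1$-dense image. Thus $\mathcal C(\Delta)$ is connected and $N_U$ acts on it coboundedly. Map the vertices of $H_U$ equivariantly to $\mathcal C(\Delta)$, using the domains preserved by their stabilisers. This map is Lipschitz, since $H_U$ has finitely many orbits of edges. By equivariance and coboundedness, it is a quasi-inverse of $r$. As there are finitely many orbits of $U$, one can choose $R$, and then $\delta>2$, that work for all of them.

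\smallskip
\noindent\textbf{Step 3.} \emph{Conditions (1) and (3).}
\smallskip

Let $\Delta,\Delta'$ be nonempty, with $\alpha,\beta$ and $\alpha',\beta'$ as in Lemma~\ref{lem:X}. In this step, if one of these is a point, then we treat it as the empty set. The points appearing in $\Lk(\Delta)$ are the ones over $\alpha\cup\beta$. Each element of $\alpha$ is adjacent to each element of $\beta$, while domains contain no edges. Hence for a domain $U$ we have $\Lambda(U)\subset\Lk(\Delta)$ if and only if $U\subset\alpha$ or $U\subset\beta$. So along an increasing chain of links, $\alpha$ and $\beta$ increase, up to interchanging them. While they stay constant, $\Xi$ increases. This gives (1), by Remark~\ref{rem:finite}(i).

After possibly interchanging $\alpha'$ with $\beta'$, we have $\alpha\cap\beta'=\beta\cap\alpha'=\emptyset$. Extend the chain of $\Delta$ downwards by $(\alpha'',\alpha''^\perp)$, where $\alpha''$ is $\alpha\cap\alpha'$ if this set is nonempty, and a point otherwise. Extend it upwards in the same way, and refine it to a maximal chain with these ends. The resulting simplex $\Sigma$ has link $\Lambda(\alpha\cap\alpha')*\Lambda(\beta\cap\beta')$. By Step~2, each $\Delta''$ in (3) has link of the form $\Lambda(U)$, so $\Sigma$ is as required. If $\Delta$ or $\Delta'$ is empty, we take for $\Sigma$ the other one.

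\smallskip
\noindent\textbf{Step 4.} \emph{Condition (4).}
\smallskip

We can assume $\Delta\neq\emptyset$. Non-adjacent vertices $u,u'$ of $\Lk(\Delta)$ lie in the same factor of the join in Lemma~\ref{lem:X}. If this is $\Xi$, then we extend $\Delta*u$ and $\Delta*u'$ to maximal simplices with the same points.

Otherwise, we can suppose that $u,u'\in\Lambda(\alpha)$ correspond to $\alpha_1,\alpha_2<\alpha$. Adjacent maximal simplices $\sigma\ni u,\sigma'\ni u'$ have points $x\leq\alpha_1$ and $x'\leq\alpha_2$. Their other points do not lie over $\alpha$, since $\alpha$ contains no edge. Hence, whichever of the two rules makes $\sigma,\sigma'$ adjacent, $x$ and $x'$ are near (possibly equal). Choose a point $y\leq\beta$. Extend $\Delta*u$ and $\Delta*u'$ to maximal simplices with points $x,y$ and $x',y$. They are adjacent by the second rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:largest}]
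By Proposition~\ref{prop:hyp}, $\widehat\Phi$ is hyperbolic. By Step~2 above, it is equivariantly quasi-isometric to $\mathcal C(\emptyset)$. A hierarchically hyperbolic group acts acylindrically on its maximal hyperbolic space \cite[Thm~K]{BHS1}, so the action on $\widehat\Phi$ is acylindrical.

Each $G_v$ has infinite centre and contains $\Z^2$. Hence it has bounded orbits in any acylindrical action of $G$ on a hyperbolic space $Z$ \cite[Thm~1.1 and Cor~7.2]{Os}. Each vertex stabiliser of $\widehat\Phi$ lies in some $G_v$, and $\widehat\Phi$ has finitely many orbits of edges. Thus an orbit map $G\to Z$ induces the required map $\widehat\Phi\to Z$.
\end{proof}

\begin{thebibliography}{BCGO2}

\bibitem[BHMS]{BHMS} J.~Behrstock, M.~Hagen, A.~Martin and A.~Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. \textbf{17} (2024); arXiv:2005.00567.

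\bibitem[BHS1]{BHS1} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces I: curve complexes for cubical groups}, Geom. Topol. \textbf{21} (2017).

\bibitem[BHS2]{BHS2} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. \textbf{299} (2019).

\bibitem[BHS3]{BHS3} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\bibitem[BCGO1]{BCGO1} M.~Blufstein, V.~Chepoi, H.~Gui and D.~Osajda, \emph{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem[BCGO2]{BCGO2} M.~Blufstein, V.~Chepoi, H.~Gui and D.~Osajda, \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.

\bibitem[Bow]{Bow} B.~Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014).

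\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CD]{CD} R.~Charney and M.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[HHP]{HHP} T.~Haettel, N.~Hoda and H.~Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. \textbf{27} (2023).

\bibitem[HMaS]{HMaS} M.~Hagen, G.~Mangioni and A.~Sisto, \emph{A combinatorial structure for many hierarchically hyperbolic spaces}, arXiv:2308.16335.

\bibitem[HMS]{HMS} M.~Hagen, A.~Martin and A.~Sisto, \emph{Extra-large type Artin groups are hierarchically hyperbolic}, Math. Ann. \textbf{388} (2024); arXiv:2109.04387.

\bibitem[HRSS]{HRSS} M.~Hagen, J.~Russell, A.~Sisto and D.~Spriano, \emph{Equivariant hierarchically hyperbolic structures for $3$-manifold groups via quasimorphisms}, arXiv:2206.12244.

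\bibitem[HH]{HH} C.~Horbez and J.~Huang, \emph{Boundary amenability and measure equivalence rigidity among two-dimensional Artin groups of hyperbolic type}, arXiv:2004.09325.

\bibitem[HO1]{HO1} J.~Huang and D.~Osajda, \emph{Large-type Artin groups are systolic}, Proc. Lond. Math. Soc. \textbf{120} (2020).

\bibitem[HO2]{HO2} J.~Huang and D.~Osajda, \emph{Quasi-Euclidean tilings over $2$-dimensional Artin groups and their applications}, arXiv:1711.00122.

\bibitem[Kal]{Kal} G.~Kalmbach, \emph{Orthomodular lattices do not satisfy any special lattice equation}, Arch. Math. \textbf{28} (1977).

\bibitem[Man]{Man} G.~Mangioni, \emph{Short hierarchically hyperbolic groups I: uncountably many coarse median structures}, arXiv:2410.09232.

\bibitem[MP1]{MP1} A.~Martin and P.~Przytycki, \emph{Acylindrical actions for two-dimensional Artin groups of hyperbolic type}, Int. Math. Res. Not. (2022); arXiv:1906.03154.

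\bibitem[MP2]{MP2} A.~Martin and P.~Przytycki, \emph{Abelian subgroups of two-dimensional Artin groups}, arXiv:2007.08288.

\bibitem[Os]{Os} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[Vas]{Vas} N.~Vaskou, \emph{The isomorphism problem for large-type Artin groups}, arXiv:2201.08329.

\end{thebibliography}

\end{document}
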